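\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{df}{Definition}[section]
\newtheorem{prop}[df]{Proposition}
\newtheorem{thm}[df]{Theorem}
\newtheorem{lem}[df]{Lemma}
\newcommand{\prf}{\noindent\textit{Proof.} }
\newcommand{\cqfd}{\hfill$\square$\medskip}
\newcommand{\pp}[1]{\medskip\noindent\textit{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\ek}{e^{-\kappa\rho}}

\title{\large FROM ALG GRAVITATIONAL INSTANTONS\\ TO EXOTIC EINSTEIN 4-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

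\begin{document}
\maketitle

\begin{abstract}
We show that a closed, simply connected topological 4-manifold can have infinitely many distinct smooth structures which all carry Einstein metrics. The metrics are obtained by closing long cusps of hyperbolic manifolds with ALG gravitational instantons. The gluing is obstructed, and we compute the obstruction from the periods of the instanton.
\end{abstract}

\section*{Introduction}

In dimension 4, the existence of an Einstein metric depends on the smooth structure and not only on the homeomorphism type \cite{kot}. Many topological 4-manifolds have infinitely many smooth structures, and one would like to know how selective the Einstein equation is among them: \textit{can infinitely many smooth structures on one closed topological 4-manifold carry Einstein metrics?}

The number of such structures can be larger than any given integer. This follows from Salvetti's surfaces \cite{sal} and the Aubin--Yau theorem; see \cite{kot} and the refinements of Braungardt and Kotschick \cite{bk}. Kähler geometry cannot give more, because Kähler--Einstein surfaces with given Betti numbers form finitely many deformation classes. The recent positive Einstein metrics of Ozuch \cite{ozu2} and Li--Sun \cite{ls} live on standard connected sums, and so add at most one structure to each homeomorphism type (compare \cite{ll}). To our knowledge the question has remained open.

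\pp{Results.} We answer it affirmatively.

\begin{thm}\label{thm_main}
For every sufficiently large integer $d$, there are infinitely many closed, simply connected, smooth 4-manifolds of Euler characteristic $64d+240$ which are all homeomorphic, are pairwise non-diffeomorphic, and each carry a metric with $\ric(g)=-3g$.
\end{thm}

The metrics come from a new kind of Dehn filling. Consider the smooth surface
\[
X=\{y^2=x^4+uv^4\}\subset \mathbb P(1,2,1)_{[x:y:v]}\times\C_u .
\]
The function $u$ is an elliptic fibration. Its only singular fibre, of Kodaira type III, consists of the two tangent spheres $C_\pm=\{u=0,\ y=\pm x^2\}$. With $E=\C/\Z[i]$, the complement of this fibre is the quotient of $\C^*\times E$ by $(\zeta,w)\sim(i\zeta,iw)$, where $u=\zeta^4$. We write $z=\zeta^3=\rho e^{i\phi}$, and call a sublevel set of $\rho$ a \textit{cap}. A cap retracts onto $C_+\cup C_-$, so it is simply connected, with Euler characteristic 3. Its boundary is
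\[
Y=(\R\times E)\big/\ (\phi,w)\sim(\phi+\tfrac{3\pi}2,iw).
\]
Let $Y(a,\ell)$ be $Y$ with the flat metric $(\frac{2\ell}{3\pi})^2d\phi^2+a^2|dw|^2$. This is a square torus of side $a$ making a quarter turn over a circle of length $\ell$.

\begin{df}
Let $N$ be an oriented complete hyperbolic 4-manifold of finite volume, and $N_0$ the complement of disjoint horospherical neighbourhoods of its cusps. Assume that each component of $\partial N_0$ is a flat torus or is isometric to $Y(a,\ell)$. A filling of $N$ is a closed manifold obtained from $N_0$ as follows. To each torus one attaches $D^2\times T^2$, with $\partial D^2$ sent to a simple closed geodesic, the slope. To each other component one attaches a cap, by an isometry with $Y(a,\ell)$ for which the complex orientation of the cap extends the orientation of $N_0$.
\end{df}

\begin{thm}\label{thm_fill}
Given $a,C_0>0$, there is $\ell_0$ with the following property. Let $N$ be as above with $\ell\ge\ell_0$, and assume that:
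\begin{enumerate}
\item $\vol(N)\le C_0\ell$, and the injectivity radius of $N$ is at least $1/C_0$ on $N_0$;
\item the toral components of $\partial N_0$ have diameter at most $C_0$.
\end{enumerate}
Then every filling of $N$ whose slopes have length at least $\ell$ carries a metric with $\ric(g)=-3g$.
\end{thm}

A cap kills the whole fundamental group of its cusp. This is why our fillings can be simply connected, while the long toral fillings of Anderson \cite{and} are aspherical.

\pp{Organization of the article.} Part 1 deduces Theorem \ref{thm_main} from Theorem \ref{thm_fill}. Part 2 proves Theorem \ref{thm_fill}, assuming a description of the ALG gravitational instantons on $X$ (Proposition \ref{prop_ALG}). Part 3, which does not rely on the other two, establishes that description.

\pp{Comments.} The idea we borrow is the one by which Auvray \cite{auv} passes from ALE to ALF instantons. He glues at the level of Kähler potentials. The precision he needs comes from identifying a coefficient at infinity with a polynomial in the periods: the volume form does not depend on the periods, and the volume of a large ball is computed in two ways. In section \ref{sec_periods} we make this computation for ALG instantons and carry it one moment further. The resulting polynomial is the obstruction to our gluing.

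Toral fillings are due to Anderson \cite{and} and Bamler \cite{bam}, and our norm on the toral ends is modelled on Bamler's. That a Kähler instanton can only be inserted where the self-dual curvature has a kernel, and that further obstructions follow, was found by Biquard \cite{biq} for ALE spaces; see also \cite{ozu1}. The Weitzenböck formula we use is in \cite{br}, see also \cite{fks}, and gluing by $L^2$ coercivity follows \cite{fp}. The ALG metrics themselves are Hein's \cite{hei2}. Complex hyperbolic cusps were closed with Tian--Yau spaces, within Kähler geometry, in \cite{fhj}.

On the topological side, Martelli \cite{mar} discovered that the complement of some Lagrangian tori in a product of surfaces is hyperbolic, and our block is a variant of his example. Long quarter-turn cusps appear in \cite{krt}. Producing exotic families by Luttinger surgeries followed by one more torus surgery is the scheme of \cite{fps}.

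\section{Construction of the smooth structures}

\subsection{Strategy of construction}

\begin{enumerate}
\item We glue $n=4d+3$ products of two four-holed spheres in a cycle. After removing the corners and some tori, we get a hyperbolic manifold with sixteen long quarter-turn cusps.
\item Replacing the corners by caps gives a symplectic manifold in which the tori are Lagrangian.
\item Luttinger surgeries with arbitrarily long slopes make its fundamental group finite.
\item In the universal cover we vary one slope. This leaves at most two homeomorphism types, but makes the Seiberg--Witten invariants unbounded.
\end{enumerate}

\subsection{A cycle of blocks}

\pp{The block.} Remove from $\R^2$ the open discs of radius $\frac14$ centred on $\Z^2$, and divide by $x\mapsto\pm x+2\Z^2$. The quotient is a four-holed sphere $P$. Its boundary circles $\gamma_j$ are indexed by $A=(\Z/2)^2$, which acts on $P$ by translations. The curves
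\begin{gather*}
P_0=\partial P,\qquad P_1=\{x_2\in\Z\},\qquad P_2=\{x_1\in\tfrac12+\Z\},\\
P_3=\{x_2\in\tfrac12+\Z\},\qquad P_4=\{x_1\in\Z\}
\end{gather*}
cut $P$ into eight pentagons, whose sides are thereby labelled cyclically by $\Z/5$. Here $P_2$ and $P_3$ are circles. Each of $P_1$ and $P_4$ consists of two arcs, called \textit{seams}, and the four seams join the four holes in a cycle.

Set $\varsigma(x_1,x_2)=(x_2,x_1)$ and $\varsigma_j(x)=\varsigma(x-j)+j$. These reflections send $P_k$ to $P_{-k}$. The \textit{block} is $B=P\times P$. It contains the sixteen \textit{corners} $\gamma_i\times\gamma_j$, and the following union of disjoint annuli, which misses the corners:
\[
\Lambda_B=\bigcup_{k=1}^4P_k\times P_{3k}.
\]

\pp{The gluing.} Take copies $B_m$ of $B$, for $m\in\Z/n$, with $n=4d+3$. Attach $P\times\gamma_j\subset B_m$ to a component of $\partial P\times P\subset B_{m+1}$ by
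\begin{equation}\label{eq_glue}
(x,y)\mapsto(\varsigma_jy,\,x+j)\ \text{ if } m=1,2,3,\qquad (x,y)\mapsto(\varsigma y,\,x)\ \text{ otherwise}.
\end{equation}
We call these junctions \textit{special} and \textit{ordinary} respectively. Both formulas define symmetries of the tiled pair $(B,\Lambda_B)$.

The annuli therefore close up into a surface $\Lambda$. At an ordinary junction they match in pairs and form four tori, one for each seam. At a special junction they form two cycles of four annuli. These are tori as well, since the translations by the four elements of $A$ compose to the identity.

The two kinds of junction permute the corners by $(i,j)\mapsto(j,i+j)$ and $(i,j)\mapsto(\varsigma j,i)$. These maps have orders 3 and 4. So the corners fall into sixteen cycles, each visiting every block once.

Near $\partial P$ we use coordinates $p\ge0$ and $q\in\R/2\Z$, where $\frac\pi2q$ is the polar angle and $dp\wedge dq$ is the euclidean area form. We extend the gluing to collars by $(p,q)\mapsto(-p,1-q)$ in the variable $y$. Near a corner set
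\[
\mathbf p=p_1+ip_2=|\mathbf p|e^{i\vartheta},\qquad \mathbf q=q_1+iq_2-\tfrac{1+i}2\in\C/2\Z[i].
\]
Passing to the next block multiplies $\mathbf p$ and $\mathbf q$ by $i$. As $n\equiv3\pmod 4$, a punctured neighbourhood of a cycle of corners is thus described by
\begin{equation}\label{eq_corner}
(|\mathbf p|,\vartheta,\mathbf q)\sim(|\mathbf p|,\vartheta+\tfrac{n\pi}2,-i\mathbf q).
\end{equation}
Let $N_0$ be the union of the blocks, minus tubular neighbourhoods of $\Lambda$ and of the corners.

\begin{lem}\label{lem_hyp}
The manifold $N_0$ is the compact part of a hyperbolic manifold $N$ satisfying conditions 1 and 2 of Theorem \ref{thm_fill}, with $a$ and $C_0$ independent of $d$, and $\ell=na/2$. On the sixteen components \eqref{eq_corner} the flat metric is $\frac{a^2}4\big((\frac2\pi d\vartheta)^2+|d\mathbf q|^2\big)$. The other components are tori.
\end{lem}
\prf In upper half-space, let $\mathcal Q$ be the region lying above the cube $[0,1]^3$ and outside the unit hemispheres centred at its four vertices of even coordinate sum. This is the right-angled polytope with ten facets and five ideal vertices of \cite{pv}. Two facets are orthogonal or asymptotic, and the asymptotic pairs form the Petersen graph. This graph determines the Gram matrix, so all its automorphisms are induced by isometries. Truncate $\mathcal Q$ along small, symmetrically chosen horospheres. The sections are cubes, whose side we call $a/2$.

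Now take a product of two pentagons, with facets $F_k$ and $F'_k$ for $k\in\Z/5$, and cut off the five disjoint squares $F_k\cap F'_{3k}$. The pairs of old facets which do not meet are $(F_k,F_{k+2})$, $(F'_k,F'_{k+2})$ and $(F_k,F'_{3k})$, and they again form the Petersen graph. In both polytopes, a set of old facets meets exactly when its members meet pairwise. The five cubes correspond in both to the five induced matchings with three edges. The two polytopes are therefore combinatorially equivalent.

The manifold $N_0$ is tiled by $64n$ copies of the second polytope, which meet locally like coordinate orthants. Replace each tile by the truncated $\mathcal Q$. This gives a hyperbolic manifold with horospherical boundary, PL homeomorphic to $N_0$. In dimension 4 a PL homeomorphism is isotopic to a diffeomorphism.

The boundary is tiled by cubes, which gives the stated metric, and each toral component has a bounded number of cubes. The volume is proportional to $n$. Finally $\pi_1(N)$ is a torsion-free subgroup of a fixed lattice, the symmetry group of the tiling of hyperbolic space by $\mathcal Q$. This bounds the injectivity radius on $N_0$ from below. \cqfd

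\subsection{A symplectic filling}

\begin{lem}\label{lem_symp}
There is a symplectic filling $Z_0$ of $N$ whose slopes are the meridians of $\Lambda$, and in which $\Lambda$ is Lagrangian.
\end{lem}
\prf The product symplectic forms of the blocks match under \eqref{eq_glue}. They define a form $\omega_0$ away from the corners, for which $\Lambda$ is Lagrangian. We modify $\omega_0$ so that the tori $\{\mathbf p=\text{const}\}$ become symplectic.

Let $\lambda:A\to\{\pm1\}$ be a non-trivial character. Since $\sum_j\lambda(j)=0$, there is a closed 1-form $\sigma_\lambda$ on $P$ equal to $\lambda(j)\,dq$ near $\gamma_j$. After averaging, translation by $j$ multiplies $\sigma_\lambda$ by $\lambda(j)$, and the reflection $(x_1,x_2)\mapsto(x_1,-x_2)$ changes its sign. This reflection fixes the seams, so $\sigma_\lambda$ restricts to zero on them.

Consider $\sigma_\lambda(x)\wedge\sigma_{\lambda'}(y)$ on $B_m$. It matches the form of the same kind on $B_{m+1}$ if the pair $(\lambda,\lambda')$ is replaced by $(\lambda\lambda',\lambda)$ at a special junction, and by $(\lambda'\circ\varsigma,\lambda)$ at an ordinary one. These substitutions have orders 3 and 4. Start on $B_1$ with two distinct non-trivial characters. Then only non-trivial characters occur, and we return to the initial pair. We obtain a closed 2-form $\Omega$ which restricts to zero on $\Lambda$ and satisfies $\Omega\wedge\omega_0=\Omega^2=0$. Hence $\omega=\omega_0+\Omega$ is symplectic, and $\Lambda$ is still Lagrangian.

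Near a cycle of corners, $\Omega=\eta\,dq_1\wedge dq_2$ with $\eta=\pm1$. The shear $\mathbf q'=\mathbf q-i\eta\mathbf p$ is compatible with \eqref{eq_corner}, and gives
\[
\omega=\eta\,(dq_1'\wedge dq_2'-dp_1\wedge dp_2).
\]
Set $\phi=-3\eta\vartheta/n$. Set $2w=\mathbf q'$ if $\eta=1$, and $2w=\overline{\mathbf q'}$ if $\eta=-1$. In both cases \eqref{eq_corner} becomes $(\phi,w)\sim(\phi+\frac{3\pi}2,iw)$, and
\[
\omega=4\omega_E+d\big(\tfrac n6|\mathbf p|^2\big)\wedge d\phi,
\]
where $\omega_E$ is the area form of $|dw|^2$.

By Lemma \ref{lem_ref} below, $X$ has a Kähler form equal to $4\omega_E+d(2\rho^2)\wedge d\phi$ for large $\rho$. So a cap can be attached symplectically, by setting $2\rho^2=\frac n6|\mathbf p|^2+\text{const}$. Undoing the shear is an isotopy from the attaching map to an isometry with $Y(a,\ell)$. \cqfd

\subsection{Surgeries on the Lagrangian tori}

We recall Luttinger surgery \cite{adk}. Let $T$ be a Lagrangian torus with meridian $\mathfrak m$, let $\mathfrak c$ be the Lagrangian push-off of a primitive class of $H_1(T)$, and let $k\in\Z$. Then refilling the complement of $T$ with slope $\mathfrak m+k\mathfrak c$ gives a symplectic manifold. The form is unchanged away from $T$, and the new core torus is Lagrangian.

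On each torus of $\Lambda$, let $\mathfrak h$ be the class of the circle factor of its annuli, and complete it to a basis $(\mathfrak h,\mathfrak v)$. Let $Z$ be obtained from $Z_0$ by the Luttinger surgeries with slopes
\[
\mathfrak m+(\mathfrak v+k\mathfrak h)\ \text{ at ordinary junctions},\qquad \mathfrak m+k\mathfrak h\ \text{ at special junctions}.
\]
We fix $k$ so large that all these slopes have length at least $\ell$.

\begin{lem}\label{lem_pi1}
We have $\pi_1(Z)\cong A$. If $T$ is one of the core tori at an ordinary junction, then $\pi_1(Z\setminus T)\to\pi_1(Z)$ is an isomorphism.
\end{lem}
\prf Each torus of $\Lambda$ contains a component of $P_1\times P_3$ or of $P_4\times P_2$ in some block. In the first case consider $\gamma_i\times c$, where $\gamma_i$ touches the relevant seam of $P_1$ and $c$ is a seam of $P_4$. This annulus meets $\Lambda$ transversally in one point, which lies on the given torus, and its two ends run into caps. Since caps are simply connected, the meridian of the torus is null-homotopic in $Z_0\setminus\Lambda$. The second case is symmetric. Hence $\pi_1(Z_0\setminus\Lambda)=\pi_1(Z_0)$.

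As $P$ is planar, $\pi_1(B)$ is normally generated by loops in the corners, and these die in the caps. By van Kampen's theorem, $\pi_1(Z_0)$ is the fundamental group of the following 2-complex. It has one vertex for each block, four edges $e_{m,j}$ from $m$ to $m+1$ corresponding to the components $P\times\gamma_j\subset B_m$, and one 2-cell along each cycle of corners.

In this group all the classes $\mathfrak m$ and $\mathfrak h$ are trivial. The surgeries at special junctions thus add no relation. At an ordinary junction, the surgery associated with the seam from $\gamma_j$ to $\gamma_{j'}$ kills $\mathfrak v$, that is, it imposes $e_{m,j}=e_{m,j'}$. Any three of the four seams connect the four holes. So the four edges are identified, whether or not $T$ is removed.

Contract the resulting ordinary edges. The remaining relations are
\[
e_{1,j}\,e_{2,i+j}\,e_{3,i}=1,\qquad i,j\in A.
\]
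Contract also $e_{1,0}$ and $e_{3,0}$. Then $e_{1,j}=e_{3,j}=e_{2,j}^{-1}$, and the relations become $e_{2,i+j}=e_{2,j}e_{2,i}$. This is a presentation of $A$. \cqfd

\subsection{Conclusion: proof of Theorem \ref{thm_main}}

The universal cover $\tilde Z$ of $Z$ is symplectic, with Euler characteristic $4(4n+16\cdot3)=64d+240$. It is a filling of a fourfold cover $\tilde N$ of $N$, in which the caps lift trivially. So Theorem \ref{thm_fill} applies to $\tilde N$ when $d$ is large, and we fix such a $d$. In particular $\tilde Z$ is Einstein, and the Hitchin--Thorpe inequality gives $b^\pm(\tilde Z)>2$.

Let $\tilde T$ be one lift of the torus $T$ of Lemma \ref{lem_pi1}, and let $U$ be the complement of a tubular neighbourhood of $\tilde T$. By that lemma $U$ is simply connected, and $b^+(U)\ge b^+(\tilde Z)-1$. For a primitive class $\mathfrak c\in H_1(\partial U)$, write $U(\mathfrak c)$ for the result of filling $U$ with slope $\mathfrak c$. Every $U(\mathfrak c)$ is simply connected, with the Euler characteristic and signature of $\tilde Z$. Its intersection form is indefinite, hence determined by its parity. By Freedman's theorem \cite{fre}, these manifolds fall into at most two homeomorphism types.

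We use two facts on Seiberg--Witten invariants, for closed manifolds with $b^+>1$.
\begin{itemize}
\item (Morgan--Mrowka--Szabó \cite{mms}.) Let $\mathfrak s_U$ be a spin$^c$ structure on $U$ whose determinant is trivial on $\partial U$. Let $S(\mathfrak c)$ be the sum of $\SW_{U(\mathfrak c)}(\mathfrak s)$ over all $\mathfrak s$ restricting to $\mathfrak s_U$. With suitable homology orientations, $S$ is the restriction of a linear form on $H_1(\partial U)$.
\item (Taubes \cite{tau}.) On a symplectic manifold, the canonical spin$^c$ structure $\mathfrak s_0$ has invariant $\pm1$. If $\SW(\mathfrak s_0+e)\neq0$ and $e\cdot[\omega]=0$, then $e=0$.
\end{itemize}
Take for $\mathfrak s_U$ the restriction of the canonical structure of $\tilde Z$. Its determinant is trivial on $\partial U$, because $\tilde T$ is a Lagrangian torus. Its other extensions to $\tilde Z$ differ from $\mathfrak s_0$ by multiples of the Poincaré dual of $\tilde T$, which pair trivially with $[\omega]$. Hence $S(\tilde{\mathfrak m})=\pm1$, where $\tilde{\mathfrak m}$ is the meridian of $\tilde T$.

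Choose $\mathfrak b$ so that $(\tilde{\mathfrak m},\mathfrak b)$ is part of a basis, and set $M_p=U(p\,\tilde{\mathfrak m}+\mathfrak b)$. Then
\[
\sum_{\mathfrak s}|\SW_{M_p}(\mathfrak s)|\ \ge\ p-|S(\mathfrak b)|.
\]
The left-hand side is a finite invariant of the oriented diffeomorphism type, and a manifold has only two orientations. So each diffeomorphism type occurs finitely often among the $M_p$. For large $p$ the new slope has length at least $\ell$, and $M_p$ is Einstein by Theorem \ref{thm_fill}. A subsequence of the $M_p$ proves Theorem \ref{thm_main}. \cqfd

\section{Einstein metrics on the fillings}

\subsection{Strategy of construction}

\pp{Outline.} We close every cusp with a toral black hole. In a quarter-turn cusp this leaves a singular core, along which the torus fibres have size $\eps\simeq1/\ell$. We replace the core by an ALG instanton scaled by $\eps$, depending on a period $t$. We then solve the Einstein equation modulo three tensors for each instanton, and cancel their coefficients by varying $t$ and two further parameters.

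\pp{Conventions.} We set $dd^c=2i\partial\bar\partial$ and $\Delta=\operatorname{tr}\nabla^2$. Unmarked norms $\|\cdot\|$ and brackets $\langle\cdot,\cdot\rangle$ are those of $L^2$. On an oriented Riemannian 4-manifold we split a symmetric 2-tensor as $h=h_0+h_1$, with $h_0$ trace-free and $h_1$ pure trace. We view $h_0$ as an anti-self-dual 2-form with values in $\Lambda^+$, and put
\[
\D h=(\sqrt2\,d^\nabla h_0,\ \nabla h_1).
\]
The notation $O(\ek)$ includes all derivatives, and $\kappa>0$ may decrease from line to line. The vector fields $K=\partial_\phi$ and $\Xi=\rho\partial_\rho$ extend holomorphically to $X$.

\pp{The instantons.} The following is proved in Part 3.

\begin{prop}\label{prop_ALG}
There are $t_0\in(0,\frac12)$ and a smooth family of hyperkähler structures $(g_t,I_1,I_2,I_3)$ on $X$, $|t|\le t_0$, with the following properties, uniformly in $t$. The metric $g_t$ is $K$-invariant, $I_1$ is the given complex structure, and $\omega_t$ denotes the corresponding Kähler form.
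\begin{enumerate}
\item $g_t=|dz|^2+|dw|^2+O(\ek)$. The field $\Xi$ is the gradient of a function $\mu_t=\frac12\rho^2+O(\ek)$, and $\Delta\mu_t=2$.
\item There is a smooth family of $K$-invariant functions $\psi_t=b_t\log\rho+O(\ek)$ on $X$, with $b_t\in\R$, such that $\Delta(\psi_t-\frac38\mu_t^2)=-3\mu_t$.
\item The form $\alpha_t=\partial_t\omega_t$ is non-zero, closed, anti-self-dual and $O(\ek)$, and
\begin{equation}\label{eq_period}
\int_X\alpha_t\wedge d\mu_t\wedge d^c\mu_t=-\frac{t(1-4t^2)}{24\pi}.
\end{equation}
\item With $\rho_+=\max(\rho,1)$, every compactly supported symmetric 2-tensor satisfies
\begin{equation}\label{eq_hardy}
\|\rho_+^{-1/6}h\|+\|\rho_+^{5/6}\nabla h\|\le C\|\rho_+^{5/6}\D h\|+C\sum_{j=1}^3\big|\langle h,\alpha_t(\cdot,I_j\cdot)\rangle\big|.
\end{equation}
\end{enumerate}
\end{prop}

Throughout this part $M$ is a filling as in Theorem \ref{thm_fill}, and $\eps=\pi a/\ell$ is small. Constants depend only on $a$ and $C_0$. The volume bound implies that the number of caps is bounded.

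\subsection{Gluing the instanton to a black hole}

\subsubsection{The black hole}

The metric
\begin{equation}\label{eq_bh}
V^{-1}dr^2+Vd\theta^2+r^2(dx_1^2+dx_2^2),\qquad V=r^2-r^{-1},\quad r\ge1,
\end{equation}
satisfies $\ric=-3g$. It is smooth at $r=1$ when $\theta$ has period $\frac{4\pi}3$. For either orientation, $W^+$ has eigenvalues $r^{-3}(1,-\frac12,-\frac12)$. Given a large $R$, we cut off the term $r^{-1}$ of $V$ in the region $\frac R2\le r\le R$. The metric is then a hyperbolic cusp near $r=R$, at the price of an error $O(R^{-3})$.

For a toral component of $\partial N_0$, take $R$ equal to $\frac3{4\pi}$ times the length of the slope. Identify the component isometrically with a quotient of $\{r=R\}$, with the slope along the $\theta$-circle. This is Anderson's metric on $D^2\times T^2$; we call this region a \textit{toral piece}.

For a component $Y(a,\ell)$, take $R=\ell/\pi$, $\theta=\frac23\phi$ and $x_1+ix_2=\eps w$. Put $\xi=1/r$. Then \eqref{eq_bh} equals $\xi^{-2}\hat g$, where
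\[
\hat g=\frac{d\xi^2}{1-\xi^3}+\frac49(1-\xi^3)\,d\phi^2+\eps^2|dw|^2
\]
is Kähler, with scalar curvature $6\xi$. The moment map of $K$ is $\hat\mu=\frac23(1-\xi)$.

We identify this space with a punctured cap by taking $\eps\rho$ as isothermal radius, with conformal factor 1 at the tip. Then $\Xi\hat\mu=|K|_{\hat g}^2=2\hat\mu-3\hat\mu^2+\frac32\hat\mu^3$. In terms of $x=\frac12\eps^2\rho^2$, this gives $\hat\mu=x-\frac32x^2+O(x^3)$. So the Kähler form is the sum of $\eps^2(\rho\,d\rho\wedge d\phi+\omega_E)$ and $dd^cF(x)$, where $F$ is analytic near 0 and
\[
x+2xF'(x)=\hat\mu,\qquad F(x)=-\tfrac38x^2+O(x^3).
\]

\subsubsection{The gluing}

On $\{\rho\le2\eps^{-1/2}\}\subset X$, we add the same potential to the instanton:
\begin{gather*}
\varphi=F(\eps^2\mu_t)+\eps^4\psi_t,\qquad \hat\omega=\eps^2\omega_t+dd^c\varphi,\\
\xi=1-\tfrac32\big(\eps^2\mu_t+\Xi\varphi-\eps^4b_t\big),\qquad g=\xi^{-2}\hat g,
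\end{gather*}
where $\hat g$ is now the Kähler metric of $\hat\omega$. If $(g_t,\mu_t,\psi_t)$ are replaced by their models at infinity, these formulas give exactly the black hole, because $\log\rho$ is pluriharmonic. We can therefore interpolate between the two metrics on $\eps^{-1/2}\le\rho\le2\eps^{-1/2}$, with an error smaller than any power of $\eps$.

This defines a metric $g$ on $M$, depending on one parameter $t$ for each cap. Set $\mathcal E=\ric(g)+3g$. Let $s=\min(1,\eps+\text{distance to the singular fibres})$. The $j$-th derivatives of the curvature are $O(s^{-2-j})$. In a cap, where $s$ is small, we have $s\simeq\eps\rho_+$ and
\begin{equation}\label{eq_close}
|\nabla^j(g-\eps^2g_t)|_g=O(s^{2-j}).
\end{equation}

In each cap define $o_j=\eps^2\alpha_t(\cdot,I_j\cdot)$ for $j=1,2,3$, cut off between $\rho=\frac12\eps^{-1/2}$ and $\rho=\eps^{-1/2}$. Then $|o_j|_g=O(\ek)$, and $\langle o_i,o_j\rangle=\eps^4\nu_t\delta_{ij}+O(\eps^6)$ with $\nu_t>0$. Let $\OO$ be the span of these tensors over all caps.

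\begin{prop}\label{prop_glue}
The tensor $\mathcal E$ is $O(\eps^3)$ in the regions $\frac R2\le r\le R$, whose total volume is $O(\eps^{-1})$. Elsewhere it is supported in the sets $\{\rho\le2\eps^{-1/2}\}$, where
\[
s^j|\nabla^j\mathcal E|_g=O(\eps^2\ek),\qquad W^+=\xi^3\operatorname{diag}(1,-\tfrac12,-\tfrac12)+O(\eps^2),
\]
the first eigenline being spanned by $\hat\omega$. In each cap,
\begin{equation}\label{eq_obs}
2\langle\mathcal E,o_1\rangle=\frac3{8\pi}\,t(1-4t^2)\,\eps^6+O(\eps^8),\qquad \langle\mathcal E,o_2\rangle,\ \langle\mathcal E,o_3\rangle=O(\eps^8).
\end{equation}
\end{prop}
\prf The first assertion follows from $R\ge\frac{3}{4\pi}\ell$ and $\vol(N)\le C_0\ell$.

On $\{\rho\le\eps^{-1/2}\}$, the function $\xi$ is a Killing potential for $\hat g$, so its hessian is $I_1$-invariant. By the conformal change formula, $\mathcal E$ is $I_1$-invariant, with associated 2-form
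\begin{equation}\label{eq_form}
\mathbf e=\mathcal E(I_1\cdot,\cdot)=-\tfrac12dd^c\log\frac{\hat\omega^2}{\eps^4\omega_t^2}+\frac{dd^c\xi}\xi+\Big(\frac{\Delta_{\hat g}\xi}\xi+\frac{3-3|d\xi|^2_{\hat g}}{\xi^2}\Big)\hat\omega .
\end{equation}
We expand in powers of $\eps^2$. Since $\Delta\mu_t=2$, the bracket vanishes at $\eps=0$. So $\mathbf e$ has no constant term, and its coefficient of $\eps^2$ is
\[
-\tfrac12dd^c\big(\Delta(\psi_t-\tfrac38\mu_t^2)+3\mu_t\big)=0 .
\]
Moreover $\mathbf e$ vanishes identically for the model data, so its derivatives with respect to $\eps^2$ are $O(\ek)$. By Taylor's formula $\mathbf e=O(\eps^4\ek)$ for $g_t$, which is the stated bound for $g$.

In the same way, the scalar curvature of $\hat g$ is $6\xi+O(\eps^2\ek)$. On a Kähler surface, $W^+$ is the scalar curvature times $\operatorname{diag}(\frac16,-\frac1{12},-\frac1{12})$. The conformal change multiplies it by $\xi^2$, which gives the formula for $W^+$.

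Now integrate \eqref{eq_form} against $\alpha_t$; boundary terms are smaller than any power of $\eps$. The first term is exact. The third contributes $O(\eps^6)$, because $\omega_t\wedge\alpha_t=0$. The second equals $d(\xi^{-1}d^c\xi)+\xi^{-2}d\xi\wedge d^c\xi$. Hence
\[
\int\mathbf e\wedge\alpha_t=\tfrac94\eps^4\int_X\alpha_t\wedge d\mu_t\wedge d^c\mu_t+O(\eps^6).
\]
As $\alpha_t$ is anti-self-dual, $\langle\mathcal E,o_1\rangle=-2\eps^2\int\mathbf e\wedge\alpha_t+O(\eps^8)$, and we apply \eqref{eq_period}. The tensors $o_2$ and $o_3$ are $I_1$-anti-invariant, hence orthogonal to $\mathcal E$. \cqfd

\subsection{Corrections on the glued metric}

\subsubsection{The gauged equation and its coercivity}

For a metric $g'$, set
\[
\Phi(g')=\ric(g')+3g'+\delta_{g'}^*\big(\delta_gg'+\tfrac12d\operatorname{tr}_gg'\big).
\]
On a closed manifold, if $\Phi(g')=0$ and $\ric(g')<0$, then $\ric(g')=-3g'$ \cite[Lemma 2.1]{and}. We write
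\[
2\Phi(g+h)=2\mathcal E+Lh+Q(h),\qquad Lh=\nabla^*\nabla h-2\mathring Rh+\mathcal E\circ h+h\circ\mathcal E,
\]
with $Q$ at least quadratic. Up to terms linear in $\mathcal E$, on trace-free tensors one has $\mathring R=W^++W^-+1$ and $\D^*\D=\nabla^*\nabla-2W^--4$, while $\mathring R=-3$ on pure traces. Therefore
\begin{equation}\label{eq_weitz}
Lh=\D^*\D h+(2-2W^+)h_0+6h_1+O(\eps^2|h|).
\end{equation}

We introduce a weight $\tau$. It equals $r^{-7/5}$ on the part $r\ge10$ of each cap, and is extended continuously by constants. Thus $\tau\simeq1$ near the singular fibres, and $\tau\simeq\eps^{7/5}$ outside the caps.

\begin{lem}\label{lem_coer}
If $h\perp\OO$, then $\|\tau s^{-1/6}h\|^2\le C\langle Lh,\tau^2h\rangle$.
\end{lem}
\prf Put $k=\tau h$. As $\tau$ is constant on the support of $\OO$, we still have $k\perp\OO$. Let $v=\max(0,1-\xi^3)$, where $\xi=1/r$ in the black hole regions and $\xi=0$ on $N_0$. By Proposition \ref{prop_glue}, $2-2W^+\ge2v-C\eps^2$. Also $|d\log\tau|^2\le\frac{49}{25}$, with support in $\{r\ge10\}$. Hence \eqref{eq_weitz} gives
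\[
\langle Lh,\tau^2h\rangle=\langle Lk,k\rangle-\int|d\log\tau|^2|k|^2\ \ge\ \|\D k\|^2+\frac1{50}\int v|k|^2-C\eps^2\|k\|^2 .
\]
It is thus enough to prove
\begin{equation}\label{eq_poinc}
\|s^{-1/6}k\|^2\le C\|\D k\|^2+C\int v|k|^2 .
\end{equation}

Fix a small $\delta>0$. At distance at least $\delta$ from the cores and the singular fibres, $v$ and $s$ are bounded below. The errors created by a cut-off at that distance are therefore controlled by the last term of \eqref{eq_poinc}. So we may assume that $k$ is supported within distance $2\delta$ of one core torus or one singular fibre.

Near a core torus, the Poincaré inequality on the normal discs gives $\|k\|\le C\delta\|\nabla k\|$. The curvature is bounded there, so $\|\nabla k\|^2\le\|\D k\|^2+C\|k\|^2$. This proves \eqref{eq_poinc} if $\delta$ is small.

Near a singular fibre, we rescale \eqref{eq_hardy} and use \eqref{eq_close} to replace $\eps^2g_t$ by $g$. Let $\mathcal N=\|s^{-1/6}k\|+\|s^{5/6}\nabla k\|$. The change in $\D$ costs $C\delta^2\mathcal N$. Since $k\perp\OO$, the last term of \eqref{eq_hardy} costs $C\eps^2\mathcal N$. Both are absorbed, and $\mathcal N\le C\|s^{5/6}\D k\|\le C\|\D k\|$. \cqfd

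The same argument, with $\tau=1$, shows that $L$ is positive and invertible in $L^2$ on the complete smooth black hole $\R^2\times T^2$.

\subsubsection{Uniform inversion}

Let $[h]_j(x)$ be the $C^{j,1/2}$ norm of $h$ on a ball of radius a small multiple of $s(x)$, pulled back by the exponential map, with derivatives scaled by $s(x)$. By the Schauder estimates, $[h]_2(x)$ is controlled by $s^2[Lh]_0$ and by the quadratic mean of $h$ on a slightly larger ball of $M$.

The toral pieces can be arbitrarily deep, and need a finer norm. On such a piece set $x_0=\theta$. To a trace-free symmetric $3\times3$ matrix $u$ we associate the tensor $r^2\sum u_{ij}dx_idx_j$. We denote by $\hat u$ this tensor cut off in the regions $2\le r\le3$ and $\frac R3\le r\le\frac R2$, so that it vanishes near both ends. Put $\varpi=r^{-1/2}+(r/R)^{1/2}$ on the toral pieces, and $\varpi=1$ elsewhere. With one matrix $u$ for each toral piece, define
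\begin{align*}
|h|_*&=\inf_{(u)}\Big(\max|u|+\sup\varpi^{-1}\big[h-\textstyle\sum\hat u\big]_2\Big),\\
\|h\|_\XX&=\eps^{-11/6}\sum_{j=0}^2\|\tau s^{j-1/6}\nabla^jh\|+|h|_*,\\
\|f\|_\YY&=\eps^{-11/6}\|\tau s^{1/6}f\|+\sup\varpi^{-1}s^2[f]_0 .
\end{align*}
Note that $\sup[h]_2\le C|h|_*$. The next lemma is verified in section \ref{sec_toral}.

\begin{lem}\label{lem_toral}
Assume that $\|h\|\le1$ and $[Lh]_0\le\varpi$ on the unit neighbourhood of a toral piece. Then there is $u$ such that $|u|\le C$ and $[h-\hat u]_2\le C\varpi$ on that piece.
\end{lem}

Before being cut off, the $o_j$ are annihilated by the operator $\D$ of $g_t$. So \eqref{eq_close} gives $|\D o_j|=O(\eps\ek)$ and $[Lo_j]_0=O(\ek)$. It follows that
\begin{equation}\label{eq_o}
\|o_j\|_\XX\le C,\qquad\|o_j\|_\YY+\|Lo_j\|_\YY\le C\eps^{1/3}.
\end{equation}

\begin{prop}\label{prop_inv}
For every $f$ there is a unique $h\perp\OO$ with $Lh-f\in\OO$, and $\|h\|_\XX\le C\|f\|_\YY$.
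\end{prop}
\prf The problem has Fredholm index zero, so only the estimate needs proof. Normalise $\|f\|_\YY=1$. Since $\tau^2h\perp\OO$, Lemma \ref{lem_coer} gives
\[
\|\tau s^{-1/6}h\|\le C\|\tau s^{1/6}f\|\le C\eps^{11/6}.
\]
Write $Lh=f+\sum\lambda_jo_j$, and pair with the $o_j$. As $L$ is self-adjoint, we get $\eps^4|\lambda_j|\le C\eps^{11/3}$. By \eqref{eq_o}, $\|Lh\|_\YY\le C$. Local $L^2$ elliptic estimates now bound the integral part of $\|h\|_\XX$.

In a cap, a ball of radius comparable to $s$ has volume at least $C^{-1}\eps^2r^2s^2$, where we set $r=1$ near the singular fibre. The quadratic mean of $h$ on it is thus at most
\[
C\eps^{11/6}\,\frac{s^{1/6}}{\tau\,\eps rs}\le C(\eps/s)^{5/6}r^{2/5}\le C .
\]
The last step uses $s\ge\eps$ for $r\le10$, and $s\simeq1$, $r\le C/\eps$ for $r\ge10$. Outside the caps, the $L^2$ norm of $h$ is at most $C\eps^{11/6-7/5}\le C$. We conclude by the Schauder estimates on the caps and on $N_0$, and by Lemma \ref{lem_toral} on the toral pieces. \cqfd

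\begin{lem}\label{lem_nonlin}
We have $\|\mathcal E\|_\YY\le C\eps^{2+1/15}$. If $|h|_*$ and $|h'|_*$ are small, then
\[
\|Q(h)-Q(h')\|_\YY\le C\eps^{-5/3}\big(\|h\|_\XX+\|h'\|_\XX\big)\|h-h'\|_\XX .
\]
\end{lem}
\prf By Proposition \ref{prop_glue}, the instantons contribute $O(\eps^{4+1/6})$ to $\|\tau s^{1/6}\mathcal E\|$, and the regions $\frac R2\le r\le R$ contribute $O(\eps^{7/5+3-1/2})$. We have $\frac75+\frac52-\frac{11}6=2+\frac1{15}$. The supremum part of $\|\mathcal E\|_\YY$ is $O(\eps^3)$.

Next, $s^2Q(h)$ is a uniformly smooth function of $(h,s\nabla h,s^2\nabla^2h)$ which vanishes to second order at 0. Since $s^{1/6-2}\le\eps^{-5/3}s^{-1/6}$, this bounds the integral part. It also bounds the supremum part outside the toral pieces.

On an exact hyperbolic cusp, adding $r^2\sum u_{ij}dx_idx_j$ gives another hyperbolic metric, and the added tensor is trace-free and divergence-free. So $\Phi$ vanishes on all these metrics, and $Q$ vanishes on these tensors. The black hole differs from the cusp by $O(r^{-3})$, and $\varpi\simeq1$ where $\hat u$ is cut off. Hence
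\[
[Q(\hat u)-Q(\hat u')]_0\le C\varpi\,(|u|+|u'|)\,|u-u'| .
\]
Every other term of $Q(h)-Q(h')$ contains a factor $h-\hat u$, $h'-\hat u'$ or their difference, and so carries the weight $\varpi$. \cqfd

\subsubsection{Conclusion: proof of Theorem \ref{thm_fill}}

For each cap choose $t\in[-t_0,t_0]$ and $y_2,y_3\in[-y_0,y_0]$, where $y_0\le1$ is to be fixed. Let $k=\eps^2\sum(y_2o_2+y_3o_3)$, summed over the caps. By \eqref{eq_o}, $\|k\|_\XX\le Cy_0\eps^2$ and $\|Lk\|_\YY\le C\eps^{7/3}$.

Let $G$ be the inverse given by Proposition \ref{prop_inv}. By Lemma \ref{lem_nonlin}, the map
\[
h\longmapsto-G\big(2\mathcal E+Lk+Q(k+h)\big)
\]
preserves a ball $\{\|h\|_\XX\le C\eps^{2+1/15}\}$, and its Lipschitz constant there is $O(\eps^{1/3})$. Its fixed point $h$ depends continuously on the parameters, and $g'=g+k+h$ satisfies $\Phi(g')\in\OO$.

We pair $2\Phi(g')=2\mathcal E+Lk+Lh+Q(k+h)$ with the tensors $o_j$ of one cap. On their support, $2-2W^+=\operatorname{diag}(0,3,3)+O(s^2)$. Thus \eqref{eq_weitz} gives, with the convention $y_1=0$,
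\[
\langle Lk,o_j\rangle=3\nu_ty_j\eps^6+O(\eps^8).
\]
The pointwise bounds on $h$ and $k$ give
\[
|\langle h,Lo_j\rangle|\le C\eps^{6+1/15},\qquad|\langle Q(k+h),o_j\rangle|\le C\eps^6(y_0+\eps^{1/15})^2 .
\]
Together with \eqref{eq_obs}, we obtain
\begin{align*}
2\eps^{-6}\langle\Phi(g'),o_1\rangle&=\tfrac3{8\pi}\,t(1-4t^2)+O(y_0^2+\eps^{1/15}),\\
2\eps^{-6}\langle\Phi(g'),o_j\rangle&=3\nu_t\,y_j+O(y_0^2+\eps^{1/15}),\qquad j=2,3 .
\end{align*}
Fix $y_0$ small, and then take $\eps$ small. Each of these functions has opposite signs on the two corresponding faces of the box of parameters. By the Poincaré--Miranda theorem, they have a common zero for all caps at once. At this point $\Phi(g')=0$, and $g'$ is smooth by elliptic regularity.

Finally, the gauge term of $\Phi(g')$ is bounded by $Cs^{-2}[k+h]_2\le C(y_0+\eps^{1/15})$, which we may take to be small. So $\ric(g')<0$, and therefore $\ric(g')=-3g'$. \cqfd

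\subsection{Verification of the technical Lemma \ref{lem_toral}}\label{sec_toral}

The 3-torus acts isometrically on the piece. Let $\bar h$ be the average of $h$ under this action.

\pp{The oscillating part.} The shell between the levels $r$ and $2r$ has bounded diameter, and volume comparable to $(r/R)^3$. The Schauder estimates therefore give $[h]_2\le C(R/r)^{3/2}$.

The average $\bar h$ can be computed over a centrally symmetric set of translations of the $x_i$, of size $O(1/R)$. The Killing fields $\partial_{x_i}$ and their derivatives are $O(r)$. Taylor's formula to second order gives
\[
|h-\bar h|\le C(r/R)^2(R/r)^{3/2}\le C\varpi .
\]
Since $L$ commutes with averaging, the Schauder estimates yield $[h-\bar h]_2\le C\varpi$.

\pp{The invariant part.} On $r\le\frac R2$ we regard $\bar h$ as an invariant tensor on a fixed complete black hole. In the natural orthonormal frame, $L$ is then the ordinary differential operator
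\[
-(r\partial_r)^2-3r\partial_r+\mathsf A,
\]
up to terms with coefficients $O(r^{-3})$. The symmetric matrix $\mathsf A$ is 0 on the trace-free tensors tangent to the levels, 4 on the mixed components, and 6 on the two remaining ones (compare \cite{and,bam}). The indicial roots are
\[
0,\quad1,\quad\tfrac{-3+\sqrt{33}}2\qquad\text{and}\qquad-3,\quad-4,\quad\tfrac{-3-\sqrt{33}}2 .
\]

On $r\le\frac R2$, write $L\bar h=f_1+f_2$, with $f_1,f_2$ defined for all $r$, $[f_1]_0\le Cr^{-1/2}$ and $[f_2]_0\le C(r/R)^{1/2}$. As $\pm\frac12$ are not indicial roots, variation of constants solves $Lk_i=f_i$ on $r\ge2$, with $k_i$ obeying the same bound as $f_i$. Cut off $k_i$ near $r=2$, and remove the compactly supported error with the $L^2$ inverse of $L$. The correction is $O(r^{-2})$ times the size of that error. We obtain solutions $k_i$, regular at the core, with $[k_1+k_2]_2\le C\varpi$.

The difference $\bar h-k_1-k_2$ belongs to the fixed finite-dimensional space of invariant solutions of $Lk=0$ which are regular at the core. No non-zero element of this space has a negative leading exponent, since it would lie in $L^2$. So the space has a basis of solutions $r^{\lambda_j}(e_j+o(1))$, with $\lambda_j=0$ or $\lambda_j\ge1$, and with linearly independent $e_j$. Those with $\lambda_j=0$ have the form $r^2\sum u_{ab}dx_adx_b+O(r^{-2})$.

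As $\bar h-k_1-k_2$ is bounded at $r=\frac R2$, its coefficients in this basis are $O(R^{-\lambda_j})$. It therefore equals $\hat u+O(r^{-2}+r/R)$, with $|u|\le C$, and likewise for its derivatives. \cqfd

\section{Asymptotics of the ALG hyperkähler metrics}

This part proves Proposition \ref{prop_ALG}.

\subsection{The instantons of type III}

\subsubsection{Basic facts and a reference metric}

The open set $\{v\ne0\}\subset X$ is $\C^2_{x,y}$, and its complement consists of two sections of the fibration. The form $\Theta=dx\wedge dy=dx\wedge du/2y$ extends to a holomorphic volume form on $X$.

The group $\C^*$ acts by $\zeta\cdot(x,y)=(\zeta x,\zeta^2y)$, multiplying $u$ by $\zeta^4$ and $\Theta$ by $\zeta^3$. Letting it act on $E=\{u=1\}$ gives the covering by $\C^*\times E$ used in the Introduction, on which $\Theta$ is a constant multiple of $dz\wedge dw$. We denote by $\vol$ the multiple of $\Theta\wedge\bar\Theta$ which is the volume form of $|dz|^2+|dw|^2$.

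The field $K$ generates $\zeta=e^{i\phi/3}$ and has three zeros. One is the origin $O$ of $\C^2$, with weights $(\frac13,\frac23)$. The other two are the points $O_\pm\in C_\pm$ where $v=0$, with weights $(-\frac13,\frac43)$.

\begin{lem}\label{lem_ref}
There is a $K$-invariant Kähler form $\omega_{\rm ref}$ on $X$, equal to $\omega_E+\rho\,d\rho\wedge d\phi$ for large $\rho$, such that $\int_{C_\pm}\omega_{\rm ref}=\frac12$ and $\int_X(\frac12\omega_{\rm ref}^2-\vol)=0$.
\end{lem}
\prf Take a Kähler form $\omega'$ with fibre area 1. Average it over the circle and over the involution $y\mapsto-y$, which exchanges $C_+$ and $C_-$. Its lift to $\C^*\times E$ is invariant under rotations of $\zeta$, and hence under $w\mapsto iw$.

Solving a Poisson equation on each fibre, write $\omega'=\omega_E+dd^cf+\beta$, where $f$ has fibrewise mean zero and $\beta$ vanishes on the fibres. Since $\beta$ is closed, its coefficient on $d\zeta\wedge d\bar w$ is constant along each fibre. By invariance under $w\mapsto iw$, this coefficient is zero. So $\beta$ comes from the base.

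Let $\chi(\rho)$ vanish near 0 and equal 1 near infinity. The form $\omega'-dd^c(\chi f)$ is Kähler near the singular fibre, positive on the other fibres, and equal to $\omega_E+\beta$ near infinity. Add a rotationally symmetric form from the base which is large on the support of $d\chi$, and which beyond it turns $\beta$ into a positive form, eventually equal to $\rho\,d\rho\wedge d\phi$. The result is Kähler. By changing this positive form on a large annulus, we can give the last integral any value. \cqfd

\subsubsection{The Ricci-flat family}

We use the theorem of Tian and Yau \cite[Thm 1.1]{ty}, see also \cite[Prop. 4.1]{hei1}, in the following special case. Let a complete Kähler surface have one end, isometric to the flat end above. Let a volume form agree with its own outside a compact set, the difference having integral zero. Then this volume form is attained by adding $dd^cf$ to the Kähler form, where $f$ is smooth, bounded with all its derivatives, and $df\in L^2$.

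This gives $\omega_0=\omega_{\rm ref}+dd^cf$ with $\frac12\omega_0^2=\vol$. The difference of two such potentials is bounded, and harmonic for the sum of the two metrics. That metric has quadratic volume growth, so the difference is constant. Hence $f$ is $K$-invariant.

\pp{Exponential decay.} On the covering of the end, let $f'$ be a derivative of $f$ along a translation of $E$. It is $\omega_0$-harmonic, lies in $L^2$, and has fibrewise mean zero. Set $J(T)=\int_{\rho>T}|df'|^2$. The Caccioppoli inequality, followed by the Poincaré inequality on $E$, gives
\[
J(T+1)\le C\big(J(T)-J(T+1)\big).
\]
So $f$ differs from its fibrewise mean $\bar f(\rho)$ by $O(\ek)$. Since $(dd^c\bar f)^2=0$, the Monge--Ampère equation shows that the flat Laplacian of $\bar f$ is $O(\ek)$. Being bounded, $\bar f$ is a constant plus $O(\ek)$. Thus $\omega_0-\omega_{\rm ref}=O(\ek)$.

\pp{The Laplacian.} Fix a small $\kappa$, and let $\mathcal C^j$ be the space of $K$-invariant functions which are $O(\ek)$ in $C^{j,1/2}$. We claim that
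\begin{equation}\label{eq_iso}
\Delta:\ \R\,\chi\log\rho\,\oplus\,\mathcal C^{j+2}\longrightarrow\mathcal C^j
\end{equation}
is an isomorphism. The function $\Delta(\chi\log\rho)$ has non-zero integral. With the maximum principle this gives injectivity, and it reduces surjectivity to data of integral zero.

Such data admit an invariant solution of finite Dirichlet energy, by the Riesz theorem. On the end this solution depends only on $(\rho,w)$, and its flat Laplacian is $O(\ek)$. Expand it in Fourier series along $E$. The non-zero eigenvalues of $E$ are at least $4\pi^2>\kappa^2$, so the non-constant part is $O(\ek)$. The mean is a constant plus $O(\ek)$, by two integrations. This proves the claim.

\pp{Varying the period.} Let $\beta_0$ be a compactly supported, $K$-invariant, closed $(1,1)$-form in the class $-\frac12c_1(\mathcal O_X(C_+))$, so that $\int_{C_\pm}\beta_0=\pm1$. The form $dd^c(\chi\log\rho)$ has compact support. By \eqref{eq_iso} and the implicit function theorem, there is a smooth family
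\[
\omega_t=\omega_0+t\beta_0+dd^cf_t,\qquad\tfrac12\omega_t^2=\vol,\qquad\int_{C_\pm}\omega_t=\tfrac12\pm t,\qquad|t|\le t_0,
\]
with $\omega_t-\omega_{\rm ref}=O(\ek)$. Together with $\Theta$, it defines the hyperkähler structures.

As $X$ is simply connected, $-\iota_K\omega_t=d\mu_t$ for a function $\mu_t$, which we normalise by $\mu_t=\frac12\rho^2+O(\ek)$. Its gradient is $\Xi$, and $\mathcal L_\Xi\vol=2\vol$. This proves point 1 of Proposition \ref{prop_ALG}.

The equation of point 2 reads $\Delta\psi_t=\frac34(|d\mu_t|^2-2\mu_t)$. Its right-hand side is $O(\ek)$, so it is solved by \eqref{eq_iso} for the metric $g_t$.

Finally, differentiating the volume constraint gives $\alpha_t\wedge\omega_t=0$. So the closed $(1,1)$-form $\alpha_t$ is anti-self-dual. It is $O(\ek)$ and has periods $\pm1$ on $C_\pm$.

\subsection{Explicit determination of the obstruction}\label{sec_periods}

We prove \eqref{eq_period}. Let $\dot\mu=\partial_t\mu_t$, so that $\dot\mu=O(\ek)$ and $d\dot\mu=-\iota_K\alpha_t$. Contracting $\alpha_t\wedge\omega_t=0$ with $K$ gives $\alpha_t\wedge d\mu_t=-d\dot\mu\wedge\omega_t$. By Stokes' theorem,
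\begin{equation}\label{eq_stokes}
\int_X\alpha_t\wedge d\mu_t\wedge d^c\mu_t=\int_X\dot\mu\,\Delta\mu_t\,\vol=2\,\frac d{dt}\int_X(\mu_t-\mu_0)\vol .
\end{equation}
To find the last integral, we compute in two ways, for large $T$, the quantity
\[
\mathcal V_t(T)=\int_{\{\mu_t\le T\}}(T-\mu_t)\vol .
\]

First, the volume form does not depend on $t$, and $\mu_t-\mu_0=O(\ek)$. Hence
\begin{equation}\label{eq_limit}
\mathcal V_t(T)-\mathcal V_0(T)\longrightarrow-\int_X(\mu_t-\mu_0)\vol\qquad\text{as }T\to\infty .
\end{equation}

Second, $\mu_t$ is a proper moment map, bounded below, with isolated critical points. The Duistermaat--Heckman formula \cite{dh,pw} states that
\[
\int_X f''(\mu_t)\vol=4\pi^2\sum_{K(p)=0}\frac{f(\mu_t(p))}{w_1(p)\,w_2(p)}
\]
for every $C^2$ function $f$ vanishing near $+\infty$, where $w_1(p),w_2(p)$ are the weights of $K$ at $p$. We take $f(\mu)=\frac16\max(T-\mu,0)^3$.

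Set $m_t=\mu_t(O)$ and $c=\frac1{6\pi}$. The field $K$ rotates $C_\pm$ with weight $\frac13$, so $\mu_t(O_\pm)=m_t+c(\frac12\pm t)$. Therefore
\begin{align*}
\mathcal V_t(T)&=\tfrac{3\pi^2}2\sum_\pm\Big[(T-m_t)^3-\big(T-m_t-c(\tfrac12\pm t)\big)^3\Big]\\
&=\tfrac{3\pi^2}2\Big[3c\,(T-m_t)^2-3c^2(\tfrac12+2t^2)(T-m_t)+c^3(\tfrac14+3t^2)\Big].
\end{align*}

By \eqref{eq_limit}, the coefficient of $T$ does not depend on $t$. This forces $m_t=m_0-ct^2$, which is the ALG counterpart of the quadratic coefficient found in \cite{auv}. Comparing the constant terms then gives
\[
-\int_X(\mu_t-\mu_0)\vol=\tfrac{3\pi^2}2c^3\big(\tfrac32t^2-3t^4\big)=\frac{t^2-2t^4}{96\pi}.
\]
Inserting this in \eqref{eq_stokes} proves \eqref{eq_period}, and with it point 3 of Proposition \ref{prop_ALG}.

\subsection{The weighted inequality}

It remains to prove \eqref{eq_hardy}. The bundle $\Lambda^+$ has a parallel frame. Up to constants, $\D$ thus consists of one copy of $d$ on functions and three copies of $d$ on anti-self-dual forms.

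\pp{The estimate on the end.} For real $\lambda$ and compactly supported $f(\rho)$, Hardy's inequality reads
\begin{equation}\label{eq_1d}
\int\rho^{5/3}\,\big|f'-\lambda f/\rho\big|^2\,\rho\,d\rho\ \ge\ \big(\lambda+\tfrac56\big)^2\int\rho^{-1/3}|f|^2\,\rho\,d\rho .
\end{equation}
The case $\lambda=0$ deals with functions.

Let $\beta$ be anti-self-dual for the flat metric, and compactly supported in $\{\rho>\rho_0\}$. The flat identity $\|\nabla\beta\|^2=2\|d\beta\|^2$, applied to $\rho^k\beta$, gives
\begin{equation}\label{eq_gard}
\|\rho^k\nabla\beta\|\le C_k\big(\|\rho^kd\beta\|+\|\rho^{k-1}\beta\|\big).
\end{equation}
On the covering of the end, $d$ commutes with averaging along $E$, so we treat separately the mean of $\beta$ and the remainder.

If $\beta$ has fibrewise mean zero and $\rho_0$ is large, then \eqref{eq_gard} and the Poincaré inequality on $E$ give
\begin{equation}\label{eq_osc}
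\|\rho^k\beta\|\le C_k\|\rho^kd\beta\| .
\end{equation}
If $\beta$ is constant along $E$, then
\[
\beta=f_1\,(\rho\,d\rho\wedge d\phi-\omega_E)+\operatorname{Re}(f_2\,dz\wedge d\bar w),\qquad|d\beta|^2\simeq|df_1|^2+|\partial_{\bar z}f_2|^2 .
\]
The deck transformation changes the sign of $dz\wedge d\bar w$. So the Fourier modes $e^{i\lambda\phi}$ of $f_2$ have $\lambda\in\frac23+\frac43\Z$, and $|\lambda+\frac56|\ge\frac16$. We apply \eqref{eq_1d} to $f_1$ with $\lambda=0$, and to each mode of $f_2$.

Altogether $\|\rho^{-1/6}\beta\|+\|\rho^{5/6}\nabla\beta\|\le C\|\rho^{5/6}d\beta\|$. For large $\rho_0$ this persists for the metric $g_t$.

\pp{The kernel.} With interior elliptic estimates, we obtain \eqref{eq_hardy} with its last term replaced by the $L^2$ norm of $h$ on a compact set. Suppose that \eqref{eq_hardy} fails. Rellich's theorem then gives, for some $t$, a non-zero $h$ with $\D h=0$ and $\rho_+^{-1/6}h\in L^2$, orthogonal to the tensors $\alpha_t(\cdot,I_j\cdot)$. Its trace is constant, hence zero. So it is enough to show that a closed anti-self-dual form $\beta$ with $\rho_+^{-1/6}\beta\in L^2$ is a multiple of $\alpha_t$.

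On the end, $\beta$ satisfies the flat equations up to $O(\ek)$. Apply \eqref{eq_osc} to cut-offs of its part of mean zero. Each application gains one power of $\rho$, so this part decays faster than any power. The coefficient $f_1$ of the mean converges exponentially to a constant, which must be zero.

Write $f_2\,dz=f_3\,d\zeta$. Then $f_3$ is invariant under $\zeta\mapsto i\zeta$, the derivative $\bar\partial f_3$ decays rapidly, and $|f_3|^2|\zeta|^{-1}$ is integrable near infinity in the $\zeta$-plane. By Cauchy's formula, near infinity $f_3$ is the sum of an entire function and of a function with an asymptotic expansion in negative powers of $\zeta$. The symmetry makes the second term $O(|\zeta|^{-4})$, and the integrability kills the first. Hence $|\beta|=O(\rho^{-2})$.

In particular $\beta$ has integral zero on the fibres. Since $C_+$ and $C_-$ generate $H_2(X)$, there is a constant $\lambda$ such that $\beta'=\beta-\lambda\alpha_t$ is exact. Integrating radially on the end gives a bounded primitive $\sigma$ of $\beta'$. As $\beta'$ is anti-self-dual,
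\[
\int_{\rho\le T}|\beta'|^2\vol=-\int_{\rho=T}\sigma\wedge\beta'=O(T^{-1}).
\]
Thus $\beta'=0$. This completes the proof of Proposition \ref{prop_ALG}, and hence of Theorems \ref{thm_fill} and \ref{thm_main}. \cqfd

\end{document}
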